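# Branch Points as Random Variables: Ranks of Split Hyperelliptic Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $J$ be the Jacobian of $y^2=(x-a_1)\cdots(x-a_{2g+1})$, where the $a_i$ are random integers in $[1,X]$. We ask how often $J(\mathbb Q)$ is generated by the Weierstrass points. As $X$ and then $g$ tend to infinity, we show that this happens at least half of the time, and that $J$ has rank at most $1$ with probability tending to $1$.

Our main theorem is that the $2^\infty$-Selmer corank is $0$ or $1$, each with probability tending to $1/2$. This is the distribution predicted by the minimalist conjecture, in a family which dominates the hyperelliptic locus and has no twisting parameter.

## 1. Introduction

Let $n=2g+1$, and let $a=(a_1,\dots,a_n)$ be a tuple of distinct positive integers. Write $J_a$ for the Jacobian of the genus $g$ curve
$$C_a:\ y^2=f(x)=(x-a_1)\cdots(x-a_n).$$
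The Weierstrass points of $C_a$ are rational, and their differences generate $J_a[2]\cong(\mathbb Z/2)^{2g}$.

### 1.1. Mordell–Weil Groups

**Question 1.1.** Do the Weierstrass points generate $J_a(\mathbb Q)$?

Both answers occur. For $a=(1,2,3)$ the answer is yes, by Fermat. For $a=(1,6,11)$ the point $(2,6)$ has infinite order.

The minimalist conjecture predicts that half of the $J_a$ have rank $0$ and half have rank $1$. Write $\operatorname{Prob}_X$ for the uniform probability on tuples in $[1,X]^n$.

**Theorem 1.2** (Corollary 6.3). *For every $\varepsilon>0$ and all sufficiently large $g$,*
$$\liminf_{X\to\infty}\operatorname{Prob}_X\big(\operatorname{rank}J_a(\mathbb Q)\le1\big)\ge1-\varepsilon,\qquad \liminf_{X\to\infty}\operatorname{Prob}_X\big(J_a(\mathbb Q)=J_a[2]\big)\ge\tfrac12-\varepsilon .$$

**Remark 1.3.** Smith [Sm1, Sm2] proved the minimalist distribution of $2^\infty$-Selmer coranks for the quadratic twists of a fixed elliptic curve. Much less is known when the curve varies in moduli, and Paterson [Pat] shows that Selmer statistics of twist families need not carry over. Bhargava–Shankar [BS] prove that at least $83.75\%$ of elliptic curves have rank at most $1$. Bhargava–Gross [BG] bound the average rank of all odd degree hyperelliptic Jacobians by $3/2$, a count in which the curves $C_a$ have density zero. To our knowledge, the minimalist distribution has not previously been obtained, even asymptotically, in a geometric family over $\mathbb Q$ without twisting. Our order of limits is that of Poonen–Stoll [PS2].

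### 1.2. Selmer Groups

Put
$$r(a)=\operatorname{corank}_{\mathbb Z_2}\operatorname{Sel}_{2^\infty}(J_a/\mathbb Q),\qquad s(a)=\dim\operatorname{Sel}_2(J_a/\mathbb Q)-2g .$$
Then $\operatorname{rank}J_a(\mathbb Q)\le r(a)\le s(a)$. Since $C_a$ has a rational point, the Cassels–Tate pairing is alternating [PS1], so $r(a)\equiv s(a)\pmod 2$.

#### 1.2.1. Theorems

**Theorem 1.4** (Theorem 6.2). *For $i\in\{0,1\}$,*
$$\lim_{g\to\infty}\ \limsup_{X\to\infty}\ \big|\operatorname{Prob}_X(r(a)=i)-\tfrac12\big|=0 .$$

If Tate–Shafarevich groups are finite, the same follows for Mordell–Weil ranks. The proof uses Ramsey's theorem, so it gives no useful rate, and it does not settle the conjecture in any fixed genus. On the way we prove the following.

**Theorem 1.5** (Theorems 3.3 and 6.1). *For each $g\ge1$, $s(a)$ is even with limiting probability $1/2$. Moreover there are $\varepsilon_g\to0$ such that, for all $k\ge0$,*
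$$\limsup_{X\to\infty}\operatorname{Prob}_X(s(a)>k)\le2^{2-k}+\varepsilon_g .$$

The closest earlier results concern $\operatorname{Sel}_2$. Yu [Yu] bounded its average size when $g=1$. Koymans–Smith [KS] determine the order of magnitude of its moments in families with constant $2$-torsion, with constants depending on the family.

#### 1.2.2. Method

The double cover $C_a\to\mathbb P^1$ is a product of $n$ quadratic characters of $\mathbb Q(x)$, and these are independent random variables. We deduce that $r(a)$ is controlled by a matrix $M(a)$ whose terms of order $2^m$ involve at most $m+3$ of the roots. This parallels the relations on grids of twists in [Sm1].

We never evaluate the higher terms, and we use no governing fields. We prove randomness only for $M(a)$ modulo $2$, which is a matrix of Legendre symbols as in [HB]. Under suitable changes of these symbols, a Schur complement of $M(a)$ varies $2$-adically like the number of changes made. The higher terms involve too few roots to cancel the carries. Hence corank $2$ can persist only in one residue class modulo $2^K$, for any given $K$.

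### 1.3. Outline

Section 2 constructs $M(a)$, and Section 3 treats parity. Section 4 proves the required randomness of Legendre symbols. Section 5 contains the combinatorial results, and Section 6 proves the main theorems.

### 1.4. Notation and Conventions

An *edge* is a pair $e=ij$ in $[n]=\{1,\dots,n\}$, and $\Delta_e=|a_i-a_j|$. For $U\subseteq[n]$ put $a_U=(a_i)_{i\in U}$. We write $[x/m]\in\mathbb F_2$ for the additive Jacobi symbol, and $\chi_d:G_{\mathbb Q}\to\mathbb F_2$ for the character of $\mathbb Q(\sqrt d)$. For linear functionals over $\mathbb F_2$, put $u\wedge u'=u\otimes u'+u'\otimes u$.

We fix an integer $K\ge2$, and a set $\Sigma\ni2$ consisting of $\infty$ and the primes up to some bound. Let $m^*$ be the part of $|m|$ prime to $\Sigma$. Call $a$ *generic* if $(\prod_i a_i\prod_e\Delta_e)^*$ is squarefree. The upper density of non-generic tuples tends to $0$ as $\Sigma$ grows.

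Let $\mathcal P_e$ be the set of primes dividing $\Delta_e^*$, which we call the primes *on* $e$, and let $\mathcal P=\bigcup_e\mathcal P_e$. We label a prime by its edge and its position in $\mathcal P_e$. The prime with a given label is then a function of $a_e$.

Asymptotic notation refers to $X\to\infty$ with the other parameters fixed, and $L=\log\log X$. Tuples with a repeated entry have probability $o(1)$ and are ignored.

## 2. Selmer Groups via the Gassner Representation

The Galois representations in this section go back to Ihara [Ih]; see also [KMT].

### 2.1. Functions of Few Roots

**Definition 2.1.** A function $h$ of $a$, with values in $\mathbb Z_2$ or $\mathbb Z/2^K$, has *type* $(W,d)$ if
$$h(a)=\sum_{W\subseteq U\subseteq[n]}2^{\max(|U|-d,0)}\,h_U(a_U)$$
for some functions $h_U$. An $n\times n$ matrix is *local* if its $(i,j)$ entry has type $(\{i,j\},1)$.

A product of functions of types $(W,d)$ and $(W',d')$ has type
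$$(W\cup W',\ d+d'-|W\cap W'|).\tag{1}$$
In particular, local matrices form a ring.

Let $F$ be the free pro-$2$ group on $x_1,\dots,x_n$, and let $F_U$ be its quotient by the $x_k$ with $k\notin U$. Let $\chi:F\to\{\pm1\}$ send every $x_i$ to $-1$. Let $\partial:F\to\mathbb Z_2^n$ be the crossed homomorphism for $\chi$ sending $x_i$ to the standard basis vector $b_i$.

Call $\theta\in\operatorname{Aut}F$ *peripheral* if each $\theta(x_i)$ is conjugate to a unit power of $x_i$. Then $\partial\circ\theta=B(\theta)\partial$, where $B(\theta)$ has columns $\partial\theta(x_i)$, and $B(\theta)\equiv1\pmod2$.

**Lemma 2.2.** *We have $B(\theta)=\sum_{U\ne\emptyset}2^{|U|-1}B_U(\theta)$, where $B_U(\theta)$ is integral, is supported on $U\times U$, and depends only on the automorphism induced on $F_U$.*

*Proof.* The ring $\mathbb Z_2[t_1,\dots,t_n]/(t_k^2-1)$ has a basis consisting of the products $\prod_{k\in W}(t_k-1)$. Lift $\partial$ to a crossed homomorphism $\tilde\partial$ over this ring, with $x_k$ acting by $t_k$.

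Consider the coefficient indexed by $W$ in $\tilde\partial(\theta x_i)_j$, and put $U=W\cup\{i,j\}$. This coefficient is unchanged on setting $t_k=1$ for $k\notin U$, after which $\tilde\partial(\cdot)_j$ factors through $F_U$.

If $j\ne i$ and $\theta x_i=\gamma x_i^\lambda\gamma^{-1}$, then $\tilde\partial(\theta x_i)_j=(1-t_i)\tilde\partial(\gamma)_j$, so only sets $W\ni i$ occur. Thus $|W|\ge|U|-1$ in all cases. Now set every $t_k=-1$. ∎

The same proof applies modulo $2^K$ to peripheral automorphisms of the finite group $\bar F=F/\Phi^{K+1}F$, where $\Phi$ denotes the Frattini subgroup.

Put $T=\{t\in\mathbb Z_2^n:\sum t_i=0\}$. For each odd prime $p$, fix a Frobenius element $\varphi_p$ and an inertia element $\tau_p$ generating tame inertia.

**Lemma 2.3.** *There are representations $\rho_a:G_{\mathbb Q}\to\mathrm{GL}_n(\mathbb Z_2)$, trivial modulo $2$, under which $T$ is the Tate module of $J_a$. For each $\sigma$, the matrix $a\mapsto\rho_a(\sigma)$ is local. For generic $a$ and $p\in\mathcal P_e$, the $(k,l)$ entry of*
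$$N_p=(\rho_a(\tau_p)-1)/2$$
*has type $(e\cup\{k,l\},2)$.*

*Proof.* Identify $F$ with the geometric pro-$2$ fundamental group of $\mathbb A^1\setminus\{a_1,\dots,a_n\}$ based at $0$, using loops which reach $a_i$ through the upper half plane. Each $\sigma\in G_{\mathbb Q}$ acts by a peripheral automorphism $\theta_a(\sigma)$. By functoriality, its effect on $F_U$ depends only on $a_U$.

The subgroup $\ker\chi$ corresponds to the cover $f(0)y^2=f(x)$, with its rational point $(0,1)$. On this subgroup $\partial$ is a homomorphism onto $T$ which kills the loops around the punctures. Comparing ranks, it identifies $T$ with the Tate module of the Jacobian of the cover. We may therefore take
$$\rho_a(\sigma)=B(\theta_a(\sigma))\prod_k(-1)^{\chi_{-a_k}(\sigma)} .$$
The scalar has type $(\emptyset,0)$, so $\rho_a(\sigma)$ is local.

For the last claim, the scalar is $1$ at $\tau_p$. If $U\not\supseteq e$, then $0$, $\infty$ and the points of $a_U$ are distinct modulo $p$. Hence $\tau_p$ acts trivially on $F_U$, by specialisation of the fundamental group [SGA1, XIII]. So only sets $U\supseteq e$ contribute to $\rho_a(\tau_p)-1$ in Lemma 2.2. ∎

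Modulo $2$ this is the usual description of $J_a[2]$, in which the Weil pairing is the dot product.

### 2.2. Local Theory

Let $a$ be generic and $p\in\mathcal P_{ij}$. Put
$$\bar\delta_p=b_i+b_j\in T/2,\qquad \epsilon_p=\sum_{k\ne i,j}[(a_i-a_k)/p].$$
The reduction of $C_a$ at $p$ has a single node, of thickness $2$, which is split exactly when $\epsilon_p=0$. By the Picard–Lefschetz formula [SGA7, IX and XV], $N_p$ has rank one on $T$, and for $t\in T$,
$$N_pt\equiv(\bar\delta_p\cdot t)\,\bar\delta_p\pmod2,\qquad N_p\varphi_pt=(-1)^{\epsilon_p}N_pt .$$
Put $\delta_p=N_p(b_i-b_k)$ for a fixed $k\ne i,j$. This lifts $\bar\delta_p$.

Since $H^1(\mathbb Q_p,T\otimes\mathbb Q)=0$, every local cocycle $c$ with values in $T$ is the coboundary of an element of $T\otimes\mathbb Q$. Viewing $\epsilon_p$ in $\{0,1\}$, we obtain
$$c(\tau_p)\in\mathbb Z_2\delta_p,\qquad N_p\,c(\varphi_p)+\epsilon_p\,c(\tau_p)=0.\tag{2}$$
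Expanding $(-1)^{\epsilon_p}$ as a product over $k$ shows that the integer $\epsilon_p$ has type $(ij,3)$.

We treat the places in $\Sigma$ by making the curve locally constant. A *Kummer cocycle* at $v$ is a cocycle $G_{\mathbb Q_v}\to T/2^K$ whose class comes from $J_a(\mathbb Q_v)$. These cocycles form the $2^K$-torsion of the divisible group $J_a(\bar{\mathbb Q}_v)/J_a(\mathbb Q_v)$. They therefore form a free $\mathbb Z/2^K$-module, whose reduction modulo $2$ is the Kummer image in $H^1(\mathbb Q_v,T/2)$.

**Definition 2.4.** A *cell* is a set of tuples defined by conditions $a_i/X\in I_i$ and $a_i\equiv\alpha_i\pmod Q$. Here the $I_i\subset(0,1)$ are disjoint closed intervals, and these data do not depend on $X$. We require the following for every $v\in\Sigma$.

1. The class of each $a_i-a_j$ in $\mathbb Q_v^\times/\mathbb Q_v^{\times2}$ is constant, as is its valuation when $v$ is finite.
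2. There is a local matrix $\Gamma_v(a)\equiv1\pmod2$ which carries the Kummer cocycles at $v$ onto a module $\mathcal K_v$ independent of $a$.

**Lemma 2.5.** *Finitely many disjoint cells cover all but an arbitrarily small proportion of tuples.*

*Proof.* Let $v$ be finite. The groups $\bar F_U$, with their Galois actions, are the fibres of a finite étale group scheme over the space of tuples $a_U$ of distinct nonzero points [SGA1, XIII]. On a small $v$-adic polydisc, continuity identifies these fibres equivariantly. The identifications respect the quotient maps between the $\bar F_U$ and the inertia classes of the punctures.

Fix a tuple $a^0$ in the polydisc. The identification of the fibres at $a$ and $a^0$ is a peripheral automorphism $\theta$ of $\bar F$, whose effect on $\bar F_U$ depends only on $a_U$. Thus $\Gamma_v(a)=B(\theta)$ is local. Up to sign, it induces the identification $J_a[2^K]\cong J_{a^0}[2^K]$ given by continuity.

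On a small enough polydisc this identification respects Kummer cocycles. Indeed, representatives of $J_a(\mathbb Q_v)/2^K$ and their division points move continuously, and the order of this quotient is determined by the Galois module $J_a[2^K]$.

At $\infty$ we may take $\Gamma_v=1$, as $\prod I_i$ is connected. Condition (1) also holds on small polydiscs, and we conclude by compactness. ∎

### 2.3. Global Theory

Fix a cell, and let $a$ be a generic member of it. The space $H=\bigoplus_{v\in\Sigma}H^1(\mathbb Q_v,T/2)$ is symplectic under the sum $\langle\ ,\ \rangle$ of the Tate pairings. It contains two Lagrangian subspaces which do not depend on $a$: the sum $\Lambda$ of the Kummer images, and the space $\mathcal U$ of global classes unramified outside $\Sigma$. Fix a Lagrangian $\Lambda'$ complementary to both. Write $c^\Lambda$ and $c^{\Lambda'}$ for the components in $H=\Lambda\oplus\Lambda'$ of a global class $c$.

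Let $\mathcal C\subset H^1(\mathbb Q,T/2)$ be the space of classes
$$c=\gamma+\sum_{p\in\mathcal P}R_p(c)\,\chi_p\bar\delta_p,\qquad \gamma\in\mathcal U,\ \ R_p(c)\in\mathbb F_2 .$$
Both $((R_p(c))_p,\gamma)$ and $((R_p(c))_p,c^\Lambda)$ are systems of coordinates on $\mathcal C$. Define
$$S_p(c)=\bar\delta_p\cdot c(\varphi_p)+\epsilon_pR_p(c),\qquad \beta(c',c)=\sum_{p\in\mathcal P}R_p(c')S_p(c)+\langle c'^{\Lambda},c^{\Lambda'}\rangle .$$

**Lemma 2.6.** *The form $\beta$ is symmetric, and its radical is $\operatorname{Sel}_2(J_a/\mathbb Q)$.*

*Proof.* The Tate pairing of $c$ and $c'$ at $p\in\mathcal P$ is $R_p(c')S_p(c)+R_p(c)S_p(c')$. So symmetry is Hilbert reciprocity. By (2), the Kummer image at $p$ is contained in $\{c:c(\tau_p)\in\mathbb F_2\bar\delta_p,\ S_p(c)=0\}$. Both spaces have dimension $2g$, so they are equal. The second claim follows. ∎

Let $\mathcal T\subset\mathcal C$ be the Kummer image of $J_a[2]$. It consists of the reductions of the cocycles $\sigma\mapsto(\sigma-1)t/2$ with $t\in T$, for which $R_p=t_i+t_j$ on $\mathcal P_{ij}$. We define a complement $\mathcal C^\circ$ of $\mathcal T$ by requiring $R_p=0$ at the largest prime on each of the $2g$ edges $1k$. The radical of $\beta$ on $\mathcal C^\circ$ has dimension $s(a)$.

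**Proposition 2.7.** *There is a square matrix $M(a)$ over $\mathbb Z/2^K$, indexed by the remaining primes of $\mathcal P$ together with a fixed finite set, with the following properties.*

1. *Modulo $2$ it is the matrix of $\beta$ on $\mathcal C^\circ$, using the first coordinate system for columns and the second for rows.*
2. *Its kernel contains $(\mathbb Z/2^K)^{r(a)}$.*
3. *Each entry has type $(W,3)$, where $W$ is the union of the edges of the primes indexing it.*

*Proof.* Let $\mathcal Z$ be the module of cocycles $G_{\mathbb Q}\to T$ with Selmer class. It is free of rank $2g+r(a)$, and it is saturated in the module of all cocycles.

Choose one finite Galois $2$-extension $\Omega/\mathbb Q$ through which all the modules $J_a[2^K]$ and all the cocycles in $\mathcal Z/2^K$ factor, as $a$ ranges over the cell. We may take it to be unramified outside $\infty$ and the primes $p\le X$, and to contain $\sqrt{-1}$ and $\sqrt p$ for these $p$. By the Burnside basis theorem, its Galois group is generated by the $\tau_p$ with $p\notin\Sigma$, together with elements $\gamma_v$ ($v\in\Sigma$) completing a dual basis to $\chi_{-1}$ and the $\chi_p$.

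Write each element of the Galois group as a fixed word in these generators $\gamma$. The cocycle relation gives
$$c(\sigma)\equiv\sum_\gamma\rho_a(w_{\sigma,\gamma})\,c(\gamma)\pmod{2^K},\tag{3}$$
with $w_{\sigma,\gamma}\in\mathbb Z[G_{\mathbb Q}]$ independent of $a$. For $c\in\mathcal Z$ we have $c(\tau_p)=\lambda_p\delta_p$ if $p\in\mathcal P$, and $c(\tau_p)=0$ for the other $p\notin\Sigma$. Take the $\lambda_p$ and the $c(\gamma_v)$ as unknowns, and define $c(\sigma)$ by (3). We impose two kinds of equation.

For $p\in\mathcal P_{ij}$, we impose the $i$th coordinate of the equation in (2). Modulo $2$ it reads $S_p(c)=0$.

For $v\in\Sigma$ and each $\eta$ in a basis of the Kummer image in $H^1(\mathbb Q_v,T/2)$, we impose $\ell_\eta(\Gamma_v(a)c)=0$. Here $\ell_\eta$ is a fixed functional on the cochains of a finite quotient of $G_{\mathbb Q_v}$, which kills $\mathcal K_v$ and reduces to $\langle\eta,\cdot\rangle$ on homomorphisms modulo $2$. It exists because $\mathcal K_v$ is free, hence a direct summand, and has isotropic reduction.

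Delete the rows and columns of the $2g$ chosen primes to obtain $M(a)$. Then (1) holds.

The cocycles $(\sigma-1)t/2$ show that the deleted coordinates map $\mathcal Z$ onto $\mathbb Z_2^{2g}$. The kernel is a summand of rank $r(a)$. By saturation it gives $r(a)$ solutions which are independent modulo $2$. This proves (2).

In the column of a prime on $e$, the $k$th coordinate of $c(\sigma)$ has type $(e\cup\{k\},2)$, by Lemma 2.3 and (1). The same holds for the other columns with $e=\emptyset$. Multiplying by $N_p$ or $\Gamma_v(a)$, or by $\epsilon_p$ on the diagonal, and using the product rule (1) again, gives the last claim. ∎

## 3. Parity

**Lemma 3.1.** *For generic $a$ in a cell,*
$$s(a)\equiv\mathrm{const}+\#\mathcal P+\sum_{i<j<k}[(a_j-a_i)/\Delta_{jk}^*]\pmod2 .$$

*Proof.* Write a class in $H^1(\mathbb Q_v,T/2)$ as a tuple $(c_i)$ of square classes with product $1$. Using additive Hilbert symbols, put
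$$Q_v(c)=\sum_{i<j}(c_i,c_j)_v+\sum_i(c_i,f'(a_i))_v .$$
This is a quadratic form which polarises to the Tate pairing. It is the difference of the Hasse invariants of the diagonal forms $\langle c_i/f'(a_i)\rangle$ and $\langle1/f'(a_i)\rangle$. These forms are isometric when $c$ is in the Kummer image [BG, §§4–5], so $Q_v$ vanishes there.

At $p\in\mathcal P$ we have $Q_p=S_p$ on unramified classes, and hence $Q_p=(R_p+1)S_p$ on $\mathcal C$. On $\Lambda'$ the form $\sum_{v\in\Sigma}Q_v$ is linear, so it equals $\langle\lambda,\cdot\rangle$ for a constant $\lambda\in\Lambda$. Reciprocity now gives
$$\beta(c,c)=\sum_pS_p(c)+\langle\lambda,c^{\Lambda'}\rangle=\beta(\omega,c),$$
where $\omega$ is defined by $\omega^\Lambda=\lambda$ and $R_p(\omega)=1$ for all $p$. A nondegenerate symmetric form over $\mathbb F_2$ is alternating or has an orthonormal basis. It follows that $\operatorname{rank}\beta\equiv\beta(\omega,\omega)\pmod 2$.

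We have $\omega=\gamma+\sum_{ij}\chi_{\Delta_{ij}^*}(b_i+b_j)$, and both $\gamma$ and the image of $\omega$ in $H$ are constant on the cell. Since $a_i\equiv a_j\pmod{\Delta_{ij}}$,
$$\sum_{p\in\mathcal P_{ij}}S_p(\omega)=\mathrm{const}+\sum_{k\ne i,j}[(a_i-a_k)/\Delta_{ij}^*].$$
By quadratic reciprocity, the three terms belonging to one triple $\{i,j,k\}$ agree up to constants. The lemma follows. ∎

The next proof uses the method of Daboussi and Kátai [Ka].

**Lemma 3.2.** *Let $A_{12},A_{13},A_{23}$ be real functions of the indicated pairs of variables, bounded by $1$. The mean of $A_{12}A_{13}A_{23}\big(\frac{a_2-a_1}{\Delta_{23}^*}\big)$ over $[1,X]^3$ is $o(1)$, uniformly in these functions.*

*Proof.* By the symmetry $a\mapsto X+1-a$, we may restrict to $m=a_2-a_3>0$. Cauchy–Schwarz removes $A_{23}$ and duplicates $a_1$. With $h(t)=(t-a_1)(t-a_1')$, it suffices to bound
$$X^{-2}\sum_{t\le X}\sum_{m\ge1}A(t)A'(t-m)\Big(\frac{h(t)}{m^*}\Big)$$
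on average over $a_1,a_1'$, for bounded $A,A'$ supported on $[1,X]$.

The symbol is completely multiplicative in $m$. By the Turán–Kubilius inequality we may replace $m$ by $pm$, averaging over a long range of large primes $p$ with weight $1/p$. Split this range into intervals $(P,2P]$ and apply Cauchy–Schwarz in $(t,m)$. It remains to show that
$$E_{p,q}=\mathbb E_{t\le X,\ m\le X/P}\ A'(t-pm)A'(t-qm)\Big(\frac{h(t)}{pq}\Big)$$
is small on average over primes $p,q\in(P,2P]$, for large fixed $P$.

Put $w=t-qm$ and $k=q-p$. Then
$$|E_{p,q}|\le\mathbb E_{w\le X}\big|\mathbb E_m\,A'(w+km)\psi_p(m)\big|,\qquad\psi_p(m)=\Big(\frac{h(w+km)}p\Big)\mathbf 1_{w+qm\le X}.$$
If $p\nmid k(a_1-a_1')$, this Legendre symbol has mean $-1/p$ over a period. For fixed $w$ and $k\ne0$, these $\psi_p$ therefore have pairwise inner products $O(P^{-2})+o(1)$. Bessel's inequality gives $\sum_p|E_{p,p+k}|^2\ll1$.

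The excluded terms form a proportion $O((\log P)/P)$ on average. Summing over $k$, the mean of $|E_{p,q}|^2$ is $O((\log P)^2/P)$. ∎

**Theorem 3.3.** *For every $g\ge1$, $s(a)$ is even with probability tending to $1/2$.*

*Proof.* In a cell, fix $a_4,\dots,a_n$. The sign given by the formula of Lemma 3.1 is then a function of the shape in Lemma 3.2, so it has mean $o(1)$. The tuples which are non-generic or lie in no cell have arbitrarily small density. ∎

## 4. Legendre Symbols

### 4.1. Recalling Analytic Results

Put $x_0=\exp(\exp\sqrt L)$ and $x_1=X^{1/L^2}$. A prime outside $\Sigma$ is *small*, *medium* or *large* according as it lies in $[1,x_0]$, $(x_0,x_1]$ or $(x_1,\infty)$.

An edge is *typical* if it has $L+O(L^{2/3})$ medium primes and $O(L^{2/3})$ others, including a large one. By the Turán–Kubilius inequality, all edges are typical with probability $1-o(1)$. We assume this throughout the section.

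An edge is *special* if it has a prime exceeding $X^{99/100}$, which we call its *top* prime. Lachand [La, Theorem 1.1] proves that, for pairwise independent linear forms on a convex body, the events that their values are $X^{1/u}$-smooth are asymptotically independent, each with Dickman's probability. We use the following case.

**Theorem 4.1** (Lachand). *The graph of special edges converges in distribution to the random graph on $[n]$ with independent edges of probability $\log(100/99)$.*

Call this graph *$N$-good* if any four vertices have a common neighbour and there is a clique on $2N+4$ vertices. For fixed $N$, its limiting probability of being $N$-good tends to $1$ as $n\to\infty$.

**Theorem 4.2** ([FI, Lemma 2]). *For coefficients bounded by $1$ and supported on odd squarefree integers,*
$$\sum_{m\le M,\ m'\le M'}\alpha_m\alpha'_{m'}\Big(\frac m{m'}\Big)\ll MM'\min(M,M')^{-1/6}(\log3MM')^{7/6}.$$

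### 4.2. Symbols on a Triple

Let $\mathcal S$ be the set of odd squarefree integers in $[1,X^{1/100}]$.

**Lemma 4.3.** *Let $D$ and $d\in\mathcal S$ be odd squarefree divisors of $\Delta_{23}$, depending only on $(a_2,a_3)$. Let $A_1,\dots,A_4$ be real functions bounded by $1$, with $A_3=0$ unless $a_2\ne a_3$ and $D>x_0$. Then*
$$\mathbb E_{a\in[1,X]^3}\sum_{p,m,m'}A_1(a_1,a_2,p,m)\,A_2(a_1,a_3,m')\,A_3(a_2,a_3,m,m')\,A_4(p,m,m')\Big(\frac Dp\Big)\Big(\frac{a_1-a_2}d\Big)\ll x_0^{-1/30}.$$
*The sum is over primes $p>x_0$ and integers $pm,m'\in\mathcal S$ with $pm\mid\Delta_{12}$ and $m'\mid\Delta_{13}$.*

*Proof.* Apply Cauchy–Schwarz to remove $A_1$, duplicating $(a_3,m')$. Apply it again to remove $A_2$, duplicating $(a_2,p,m)$. The fourth power of our expression is then at most $(\log X)^{O(1)}$ times
$$\mathbb E_{a_2^0,a_2^1,a_3^0,a_3^1}\sum_{p_i,m_i,m'_j}\vartheta\prod_{i,j\in\{0,1\}}A_3(a_2^i,a_3^j,m_i,m'_j)\,A_4(p_i,m_i,m'_j)\Big(\frac{D_{ij}}{p_i}\Big).$$
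Here $\vartheta$ is the mean over $a_1$ of $\prod_{i,j}\big(\frac{a_1-a_2^i}{d_{ij}}\big)$ times the indicator of the congruences $a_1\equiv a_2^i\ (p_im_i)$ and $a_1\equiv a_3^j\ (m'_j)$. This function has period at most $X^{8/100}$. We may therefore take $\vartheta$ to be its mean over a period, with total error $O(X^{-1/2})$.

Let $\vartheta'$ be the same mean without the congruence modulo $p_0$, and let $\mu=\operatorname{lcm}(m_0,p_1m_1,m'_0,m'_1)$. Then $\vartheta'$ is independent of $p_0$, $|\vartheta'|\le1/\mu$, and the sum of $1/\mu$ over the variables other than $p_0$ is $(\log X)^{O(1)}$.

We have $\vartheta=\vartheta'/p_0$ unless $p_0$ is one of the $O(\log X)$ primes dividing $\mu\prod d_{ij}$. For such a prime, $|\vartheta|\le1/(\mu p_0)$ if $p_0\nmid\mu$. If $p_0\mid\mu$, then $\vartheta$ vanishes unless $a_2^0$ is congruent modulo $p_0$ to another of the four variables, which has probability $O(1/p_0)$. So replacing $\vartheta$ by $\vartheta'/p_0$ costs $(\log X)^{O(1)}/x_0$.

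Now fix every variable except $p_0$ and $a_3^0$. The summand is $\frac1{\mu p_0}\big(\frac{D_{00}}{p_0}\big)$ times a bounded function of $p_0$ and a bounded function of $a_3^0$. A given value $D$ of $D_{00}$ occurs with probability at most $1/D$. Theorem 4.2, applied on dyadic ranges, bounds the total by $(\log X)^{O(1)}x_0^{-1/6}$. ∎

The *edge data* of $e$ record whether $e$ is special and, for each label on $e$, whether the prime is small, medium or large, together with its square classes at $\Sigma$. They determine $[p/q]+[q/p]$, and $[d/p]$ for $\Sigma$-units $d$. The *symbols* of a triple are the $[q/p]$ with $p,q$ on different edges of the triple. On a cell, the edge data and the symbols of all triples determine $\beta$.

We attach two lists to the triple $\{1,2,3\}$, and *mark* some of their members.

**List A** consists of the symbols between medium primes, one for each pair, and the residues $[(a_i-a_k)/p]$ for medium $p$ on $ij$. The symbols are marked.

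**List B** is defined when $12$ and $13$ are special. Consider:

- $[q/p]$, for $p$ a non-top prime on $12$ or $13$, and $q$ on $23$;
- $[q/p]$, for $p$ and $q$ non-top primes on $12$ and $13$ respectively;
- $[(a_1-a_2)/q]$, for $q$ on $23$.

Modulo a prime on one edge, the other two differences agree up to sign. These relations show that, on a cell, the quantities above and the edge data determine all symbols of the triple. Call $[(a_1-a_2)/q]$ *uncontrolled* if $23$ is special and $q$ is its top prime, or if $23$ is not special and $q$ is large. List B consists of the remaining quantities. We mark $[q/p]$ when $p$ is on $12$, $q$ is on $23$, and neither is small.

Let $V_e$ be the span of the functionals $R_q+R_{q'}$ for non-small primes $q,q'$ on $e$, and let $P$ be the top prime on $12$. Suppose that two marked symbols $[q/p]$ and $[q'/p]$ change, while the other quantities above stay fixed. Then $[q/P]$ and $[q'/P]$ change, and no other symbol does, apart from reciprocals. The effect is the *flip*
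$$\beta\longmapsto\beta+(R_p+R_P)\wedge(R_q+R_{q'}).\tag{4}$$
Flips generate the addition of $u\wedge\eta$ for all $u\in V_{12}$ and $\eta\in V_{23}$.

**Proposition 4.4.** *Restrict the uniform measure to the triples in a cell with typical edges and $(\Delta_{12}\Delta_{13}\Delta_{23})^*$ squarefree. Let $Y$ consist of functions of $(a_1,a_2)$, of $(a_1,a_3)$ and of $(a_2,a_3)$. Suppose that $Y$ determines the edge data and takes at most $\exp(L^{O(1)})$ values. For either list, replacing the marked members by fresh independent uniform bits changes the joint law of $Y$ and the list by $o(1)$ in total variation.*

*Proof.* There are $\exp(L^{O(1)})$ pairs consisting of a value of $Y$ and a character of the list. So it suffices to bound by $O(x_0^{-1/30})$ each Fourier coefficient which involves a marked symbol $[q/p]$. After relabelling, $p$ is on $12$ and $q$ is on $23$.

Let $pm$ and $m'$ be the products of the non-large primes (List A), or of the non-top primes (List B), on $12$ and $13$. Conditions on pairs of roots go into $A_1,A_2,A_3$ in Lemma 4.3. Outside an event of probability $O(1/x_1)$, coprimality of the $\Delta_e^*$ is the condition $(pm,m')=1$. This goes into $A_4$, as do the symbols between $12$ and $13$. The residues at primes on $23$ give $d$. The other factors not involving $p$ go into $A_3$.

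Up to a sign fixed by the edge data, what remains is $(D/p)$ for a divisor $D$ of $\Delta_{23}^*$. If the character involves the residue at $p$ in List A, then $D$ is divisible by the large primes on $23$. Otherwise $q\mid D$. In both cases $D>x_0$, and Lemma 4.3 applies. ∎

When the other roots are fixed, $Y$ may include all edge data and the symbols of all other triples.

### 4.3. Ramification of Selmer Classes

**Definition 4.5.** A class $c\in\mathcal C$ is *nearly Selmer* if $S_p(c)=0$ for all but at most $\log L$ primes $p\in\mathcal P$. It is *balanced* on $e$ if the proportion of non-small primes on $e$ with $R_p(c)=1$ is within $L^{-1/20}$ of $1/2$.

**Proposition 4.6.** *Outside an event of probability $o(1)$, the following holds for generic $a$ in a cell. If the special graph is $0$-good, then every nearly Selmer class outside $\mathcal T$ is balanced on every special edge.*

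We first prove three lemmas. Each is asserted for generic $a$, outside an event of probability $o(1)$.

**Lemma 4.7.** *A nearly Selmer class which is killed by every $V_e$ lies in $\mathcal T$.*

*Proof.* Take an edge $ij$, a set $W\subseteq[n]\setminus\{i,j\}$, and a signed squarefree integer $d$ composed of primes in $\Sigma$ and small primes in $\mathcal P$. We claim that, simultaneously for all $(d,W)\ne(1,\emptyset)$, at least $L/4$ medium primes $p$ on $ij$ satisfy
$$\Big[d\prod_{k\in W}(a_i-a_k)\Big/p\Big]=1.\tag{5}$$

Fix $d$. By typicality we may assume $\log\log(4|d|)\ll\sqrt L$. The condition that $p\mid\Delta_{ij}$ and (5) holds depends on $a$ modulo $p$. Its density is $1/(2p)+O(p^{-2})$ if $W\ne\emptyset$, and $(1-(\frac dp))/(2p)$ otherwise. Using $L(\sigma,(\frac d\cdot))\ll\log(4|d|)$ for $\sigma>1$ and $d\neq1$, these densities sum over the medium primes to at least $L/2-O(\sqrt L)$.

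By the Chinese remainder theorem, moments of order at most $L$ of the count agree with those of the independent model, up to $X^{-1+o(1)}$. This remains true jointly with the condition $d^*\mid\prod_e\Delta_e$, whose density is at most $\prod_{p\mid d^*}n^2/p$. In the model, the central moment of order $2k\le L$ is $O(kL)^k$. Taking $k$ to be a small multiple of $L$, the probability of failure for this $d$ is at most
$$e^{-k}\prod_{p\mid d^*}\frac{n^2}p+X^{-1+o(1)}.$$
There are $X^{o(1)}$ values of $d$, and the sum over them is $e^{-k+O(\sqrt L)}+o(1)=o(1)$. This proves the claim.

Now suppose that $R_p(c)=\kappa_e$ for all non-small $p$ on each edge $e$. For medium $p$ on $ij$, the value $S_p(c)$ has the form (5), with $W=\{k:\kappa_{ij}+\kappa_{ik}+\kappa_{jk}=1\}$. As $c$ is nearly Selmer, $W$ is always empty. Hence $\kappa_{ij}=t_i+t_j$ for some $t\in T/2$.

Subtracting an element of $\mathcal T$, we may assume $\kappa=0$. Then $S_p(c)=[c_ic_j/p]$, so the claim shows that the square classes $c_i$ are all equal. Their product is $1$ and $n$ is odd, so $c=0$. ∎

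**Lemma 4.8.** *For every edge $e_0$, the radical of $\beta$ on the common kernel of $V_{e_0}$ has dimension $O(L^{3/4})$.*

*Proof.* The classes $\chi_q\bar\delta_q$, for medium $q$ not on $e_0$, span a subspace of codimension $O(L^{2/3})$ in this kernel. The contribution of $\Sigma$ to $\beta$ has bounded rank. So it suffices to treat the matrix $A=(S_p(\chi_q\bar\delta_q))$ on these primes.

Apply Proposition 4.4 with List A to each triple in turn. We may then treat the blocks of $A$ between adjacent edges as independent and uniform, subject to reciprocity, with the other entries fixed.

Let $x=(x_e)$ be a vector whose nonzero blocks form the set $E$, and let $E'$ be the set of edges other than $e_0$ adjacent to a member of $E$. The mean of $(-1)^{w^{\mathsf T}Ax}$ vanishes unless $w_{e'}\otimes x_e=x_{e'}\otimes w_e$ for all adjacent $e,e'$. This forces $w_{e'}\in\{0,x_{e'}\}$ for $e'\in E'$. Therefore
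$$\operatorname{Prob}(Ax=0)\le2^{-|E'|L+O(L^{2/3})}.$$

We have $|E'|\ge|E|$. Indeed, $E\setminus E'$ is a matching. If $n\ge5$, each of its members has at least two neighbours in $E'\setminus E$, and each such neighbour meets at most two of its members. The case $n=3$ is immediate. So the expected size of $\ker A$ is $2^{O(L^{2/3})}$, and Markov's inequality finishes the proof. ∎

**Lemma 4.9.** *If $12$ and $13$ are special, then every nearly Selmer class which is not killed by $V_{23}$ is balanced on $12$. The same holds for every triple.*

*Proof.* Condition on the edge data, on the symbols of the other triples, and on List B up to flips. Take a union bound over the $2^{O(L^{2/3})}$ values of the uncontrolled quantities. By Proposition 4.4 we may assume
$$\beta=\beta_0+\sum_{k,l}A_{kl}\,u_k\wedge\eta_l,$$
where $(u_k)$ and $(\eta_l)$ are bases of $V_{12}$ and $V_{23}$, and $A$ is uniform. Put $m=\dim V_{12}$. Let $\mathcal C'$ be the common kernel of $V_{12}$, and $Z$ the radical of $\beta$ on $\mathcal C'$. This radical does not depend on $A$, and by Lemma 4.8 we may assume $\dim Z=O(L^{3/4})$.

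For a nearly Selmer class $c$, there are $2^{O(L^{3/4})}$ possibilities for the functional $h=\beta(\cdot,c)$. If $c$ is not balanced on $12$, Hoeffding's inequality leaves at most $2^m\exp(-L^{4/5})$ possibilities for $x=(u_k(c))_k$.

Fix $h$ and $x$, and condition on $x^{\mathsf T}A$. The equation $\beta(\cdot,c)=h$, restricted to $\mathcal C'$, now confines $c$ to a known coset of $Z$. For each $c$ in this coset with $x'=(\eta_l(c))_l\ne0$, the full equation prescribes $Ax'$. This has conditional probability at most $2^{1-m}$. The total probability is at most $2^{O(L^{3/4})}\exp(-L^{4/5})=o(1)$. ∎

*Proof of Proposition 4.6.* By Lemma 4.7, the class is not killed by some $V_{ij}$. Let $kl$ be special. Choose a common neighbour $m$ of $i,j,k,l$, and a common neighbour $m'$ of $i,m,k,l$. Lemma 4.9 shows successively that the class is balanced on $im$, $mm'$, $mk$ and $kl$. ∎

## 5. Polynomial Matrices on Cubes

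### 5.1. Anti-concentration

We write functions of $y,z\in\{0,1\}^N$ as multilinear polynomials. Call a polynomial *homogeneous* if the coefficient of a monomial is unchanged by order-preserving relabelling of its indices. The next lemma adapts an argument of Alon–Beigel [AB].

**Lemma 5.1.** *Fix $d$, $N'$ and a finite abelian group of coefficients. If $N$ is large and $A$ has degree at most $d$, then the cube can be partitioned into subcubes, each with $N'$ free indices, as follows.*

*On each subcube, $A$ is a sum of restrictions of homogeneous polynomials $A^{(k)}$, for $0\le k\le d$. The index set of $A^{(k)}$ contains the free indices, and its monomials involve exactly $k$ indices. The coefficient of a monomial in $A^{(k)}$ is its coefficient in $A$, plus a sum of coefficients in $A$ of multiples of it with more indices.*

*Proof.* By Ramsey's theorem there is a large set of indices on which the terms involving $d$ indices form a homogeneous polynomial $A^{(d)}$. Fix the other variables in every possible way; this does not alter those terms. Subtract $A^{(d)}$, and apply the same argument to the remainder with $d-1$ in place of $d$. ∎

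With only one variable for each index, the lemma makes $A$ symmetric on each subcube.

Consider a square matrix $M$ over $\mathbb Z/2^K$ with two distinguished indices $1,2$. Call it *degenerate* if there are vectors $v,w$ with
$$Mv=0,\quad w^{\mathsf T}M=0,\quad(v_1,v_2)\equiv(0,1),\quad(w_1,w_2)\equiv(1,0)\pmod2 .$$

**Proposition 5.2.** *Given $K$ and $k_0$, there is $N_0$ with the following property. Let $M(y,z)$, for $y,z\in\{0,1\}^{N_0}$, be indexed by $O\sqcup I$, where $1,2\in O$ and $|O|\le k_0$. Suppose that:*

1. *The coefficient of a monomial of degree $k\ge1$ is divisible by $2^{k-1}$. It is divisible by $4$ if the monomial involves both $y$ and $z$.*
2. *Modulo $2$, $M$ is symmetric, $M_{II}$ is constant and invertible, and $M_{bI}$ is constant for $b\in O\setminus\{1,2\}$.*
3. *Modulo $2$, $M_{1I}=\mathrm{const}+\sum y_j\eta_j$ and $M_{2I}=\mathrm{const}+\sum z_j\eta'_j$, where $(\eta_jM_{II}^{-1}\eta_l'^{\mathsf T})_{j,l}$ is the identity matrix.*

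*Then $M(y,z)$ is degenerate for a proportion at most $2^{1-K}$ of the points $(y,z)$.*

*Proof.* Degeneracy is unchanged on passing to the Schur complement $A=M_{OO}-M_{OI}M_{II}^{-1}M_{IO}$. Write $E_{ij}$ for the matrix units. Say that a monomial has *depth* $m$ if $m$ is the smaller of its degrees in $y$ and in $z$. We claim:

- (a) coefficients of $A$ of depth $m\ge1$ are divisible by $2^{m-1}$;
- (b) those of depth at least $2$ are divisible by $4$, outside the entries $(1,1)$ and $(2,2)$;
- (c) the terms of positive depth are congruent to $\sum_jy_jz_j(E_{12}+E_{21})$ modulo $2$.

The polynomials whose coefficients of degree $k$ are divisible by $2^{\lceil k/2\rceil}$ form a ring. It contains the entries of $M_{II}$, and hence of its inverse. Therefore the coefficients of $A$ of degree $k\geq2$ are divisible by $2^{\lceil(k-2)/2\rceil}$. This proves (a), and shows that $A$ has degree at most $2K$.

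Modulo $4$, neither $M$ nor $M_{II}^{-1}$ has a monomial of positive depth. Let $\ell_b$ be an affine-linear lift of the row $M_{bI}$ modulo $2$. Then, modulo $4$, the terms of positive depth in $A_{bb'}$ come from a constant bilinear form in $\ell_b,\ell_{b'}$, or from twice a function of $y$ alone or of $z$ alone, multiplied by at most one coordinate of each of $\ell_b$ and $\ell_{b'}$. Depth $2$ therefore requires $b=b'\in\{1,2\}$. This proves (b), and (c) follows from hypotheses (2) and (3).

Apply Lemma 5.1 to $A$. Properties (a)–(c) are inherited by the coefficients of the $A^{(k)}$. On a subcube, group the free indices into consecutive pairs $j<j'$. Call a pair *active* if $(y_j,y_{j'})=(1,0)$ and $z_j+z_{j'}=1$. If $N'$ is large, almost all points have many active pairs. Fix the set of active pairs and all other variables. Then $A$ becomes a polynomial $\sum_Sc_S\prod_{i\in S}t_i$, where $t_i=z_j$ on the $i$th active pair.

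Consider the monomials of $A^{(k)}$ with no $y$-variable in the interval $[j,j']$. By homogeneity, their sum depends on the $z$-variables in that interval only through their total, so it does not depend on $t_i$. This remains true if we prescribe which other intervals contain a $y$-variable.

Consequently $c_S$ is an integer combination of coefficients of monomials which have both a $y$-variable and a $z$-variable in each interval of $S$. These have depth at least $|S|$. So $c_S$ is divisible by $2^{|S|-1}$, it satisfies (b) when $|S|=2$, and $c_{\{i\}}\equiv E_{12}+E_{21}\pmod2$.

Apply Lemma 5.1 again, now in the variables $t_i$. On each of the resulting subcubes, $A$ is a function of the number $m$ of free $t_i$ equal to $1$:
$$A(m)=\sum_kc_k\binom mk ,$$
where $c_k$ satisfies the same congruences as the $c_S$ with $|S|=k$.

Suppose that $m-m'$ has $2$-adic valuation $\nu<K$. Then $\binom mk-\binom{m'}k$ has valuation at least $\nu-\lfloor\log_2k\rfloor$. Since $k-1>\lfloor\log_2k\rfloor$ for $k\ge3$,
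$$A(m)-A(m')\equiv2^\nu(E_{12}+E_{21}+\alpha E_{11}+\alpha'E_{22})\pmod{2^{\nu+1}}$$
for some $\alpha,\alpha'$. If both matrices were degenerate, take $v$ for $A(m)$ and $w$ for $A(m')$. Then $w^{\mathsf T}(A(m)-A(m'))v$ would be both $0$ and congruent to $2^\nu$ modulo $2^{\nu+1}$, which is impossible.

So degeneracy confines $m$ to one class modulo $2^K$. On a large subcube, such a class has probability arbitrarily close to $2^{-K}$. ∎

### 5.2. Independent Coordinates

Changing one root changes many primes at once. To change the symbols of one triple at a time, we use a finite form of the Aldous–Hoover representation [Al]. We prove it by the entropy argument known as pinning; see [RT].

**Lemma 5.3.** *Let $a_1,\dots,a_n$ be independent. For each $U\subseteq[n]$, let $\phi_U(a_U)$ take at most $\exp(L^{O(1)})$ values. Then there are functions $Y_U(a_U)$, also taking at most $\exp(L^{O(1)})$ values, such that:*

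1. *$Y_U$ determines $\phi_U$.*
2. *The law of $(Y_U)_U$ is within $o(1)$, in total variation, of a model in which each $Y_U$ is a function of $(Y_W)_{W\subsetneq U}$ and a variable $\xi_U$, the $\xi_U$ being independent.*

*Proof.* Take independent copies $a^{d,t}$ of $a$, for $1\le d\le n$ and $t\ge1$, and integers $T_1,\dots,T_n$. Let $Y_U$ list all values $\phi_W(b)$ in which each $b_i$ is either some $a_i^{d,t}$ with $d>|U|$ and $t\le T_d$, or is $a_i$ with $i\in U$.

Choose each $T_d$ uniformly from $[0,L^{C_d})$, where the constants $C_n,\dots,C_1$ increase rapidly. If $|U|=d\ge1$, then $Y_U$ does not involve $T_d$, and the logarithm of its number of values is $o(L^{C_d})$.

Let $h_t$ be the entropy of $Y_U$ when $T_d=t$, given the copies, the other $T_{d'}$, and $(Y_W)_{W\subsetneq U}$. Regard $(a_i)_{i\notin U}$ as part of one further copy at level $d$. Then every $Y_W$ with $W\not\supseteq U$ is a sublist of the enlarged list $Y_{W\cap U}$. Hence, given the copies and the $T_{d'}$,
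$$I\big(Y_U;\ (Y_W)_{W\not\supseteq U}\ \big|\ (Y_W)_{W\subsetneq U}\big)\le h_{T_d}-h_{T_d+1}.$$
The right side telescopes, so its mean is $o(1)$.

Fix the copies and the $T_d$ so that the sum of these mutual informations is $o(1)$. Define the model by generating the $Y_U$ in order of increasing $|U|$, each with its true conditional law given $(Y_W)_{W\subsetneq U}$. By the chain rule, the relative entropy of the true law with respect to the model is $o(1)$. Pinsker's inequality completes the proof. ∎

## 6. Proofs of Main Theorems

For a special edge with top prime $P$, a *test functional* is $u=R_p+R_P$, where $p$ is chosen uniformly from the other non-small primes on the edge. If $c$ is balanced on the edge, then $u(c)$ is asymptotically uniform.

**Theorem 6.1.** *Let $\varepsilon_g$ be the limiting probability that the special graph is not $0$-good. Then $\varepsilon_g\to0$, and*
$$\limsup_{X\to\infty}\operatorname{Prob}_X(s(a)>k)\le2^{2-k}+\varepsilon_g .$$

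*Proof.* The first claim follows from Theorem 4.1. By Lemma 2.5, and since $\Sigma$ is arbitrary, we may work with the generic tuples in a cell which have a given $0$-good graph. We may also assume the conclusion of Proposition 4.6. Relabel so that $\{1,2,3\}$ is a special triangle, and choose a test functional $u$ on $12$.

If $s(a)>k$, then $u$ is nonzero on the radical of $\beta|_{\mathcal C^\circ}$ with probability at least $1/2-o(1)$. When this happens, the radical $Z$ of $\beta$ on $\ker u\subset\mathcal C^\circ$ lies in the full radical and has dimension at least $k$. Moreover $V_{23}$ restricts onto the dual of $Z$, by Proposition 4.6.

Condition on the edge data, the symbols of the other triples, and List B up to the flips $\beta\mapsto\beta+u\wedge\eta$ with $\eta\in V_{23}$. Fix one of the two values of the uncontrolled quantity. The flips do not change $Z$. If $u(c_0)=1$, they add $\eta$ to $\beta(c_0,\cdot)|_Z$, which must vanish. By Proposition 4.4 this has probability at most $2^{-k}+o(1)$. The two values and the factor $1/2$ give the bound $2^{2-k}$. ∎

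**Theorem 6.2** (Theorem 1.4). *For $i\in\{0,1\}$,*
$$\lim_{g\to\infty}\ \limsup_{X\to\infty}\ \big|\operatorname{Prob}_X(r(a)=i)-\tfrac12\big|=0 .$$

*Proof.* By Theorem 3.3 it suffices to show that $r(a)\ge2$ is rare. Given $\varepsilon>0$, make the following choices in order.

- Take $k$ and $K$ with $2^{-k},2^{-K}<\varepsilon$.
- Take $N_0$ from Proposition 5.2 with $k_0=k+4$.
- Take $N$ so that a uniform $N\times N$ matrix over $\mathbb F_2$ has an $N_0\times N_0$ identity submatrix with probability at least $1-\varepsilon$.
- Take any $n$ so large that the special graph is $N$-good with limiting probability at least $1-\varepsilon$.
- Take $\Sigma$ so that non-generic tuples have upper density at most $4^{-N}\varepsilon$.
- Take disjoint cells covering all but a proportion $\varepsilon$ of tuples.

We work in one cell at a time. Error probabilities are averaged over the cells, and the constants in $O(\varepsilon)$ are absolute.

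*Reduction to degeneracy.* Use the special graph to select a clique, and relabel it as $\{1,2,3,4\}\sqcup\mathcal J\sqcup\mathcal J'$, with $|\mathcal J|=|\mathcal J'|=N$. Choose independent test functionals $u_1$ on $12$ and $u_2$ on $34$. Let $\mathcal D$ be the event that $M(a)$ has right and left kernel vectors whose reductions $v,w\in\mathcal C^\circ$ satisfy
$$(u_1(v),u_2(v))=(0,1),\qquad(u_1(w),u_2(w))=(1,0).$$

Suppose $r(a)\ge2$. By Proposition 2.7 and the Smith normal form, both kernels have reductions of dimension at least $2$. So we can choose distinct nonzero reductions $v,w$. The Selmer classes $v$, $w$ and $v+w$ are balanced on $12$ and $34$, by Proposition 4.6. Hence $\mathcal D$ has conditional probability at least $1/16-o(1)$. In view of Theorem 6.1, it suffices to prove
$$\operatorname{Prob}\big(\mathcal D\text{ and }s(a)\le k\big)=O(\varepsilon)+o(1).\tag{6}$$

*Construction of a cube.* Let $\phi_U$ record the following information about $a_U$, with a dummy value where it is undefined or an edge is not typical: whether $a_U$ is generic, its edge data and symbols, and the terms $h_U$ of the entries of $M(a)$ given by Proposition 2.7(3). The roots are independent on a cell, so Lemma 5.3 applies. We may prove (6) in its model.

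Put $U_j=\{1,2,j\}$ and $V_j=V_{2j}$ for $j\in\mathcal J$. Put $U_j=\{3,4,j\}$ and $V_j=V_{4j}$ for $j\in\mathcal J'$. Write $u^{(j)}$ for $u_1$ or $u_2$ accordingly.

Condition on the test functionals and on every $\xi_U$ other than the $\xi_{U_j}$. This fixes the edge data, and the symbols of all other triples. For each $j$, condition also on the symbols of $U_j$ up to the flips $u^{(j)}\wedge V_j$, including its uncontrolled quantity. The $\xi_{U_j}$ remain independent.

Now draw two independent values of each $\xi_{U_j}$. Let $y_j$ select between them for $j\in\mathcal J$, and $z_j$ for $j\in\mathcal J'$. Each of the $4^N$ vertices of this cube has the law of the model. So, outside probability $O(\varepsilon)+o(1)$, every vertex carries the data of an actual generic tuple which satisfies the conclusion of Proposition 4.6. By (4), on such a cube,
$$\beta(y,z)=\beta_0+u_1\wedge\sum_{j\in\mathcal J}y_j\eta_j+u_2\wedge\sum_{j\in\mathcal J'}z_j\eta_j,\tag{7}$$
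where $\eta_j\in V_j$ is the difference between the two draws.

The term $h_U$ depends on the $j$th variable only if $U\supseteq U_j$. It is multiplied by $2^{\max(|U|-3,0)}$ in $M$. A monomial of degree $d$ requires $|U|\ge d+2$, and $|U|\ge d+4$ if it involves both $y$ and $z$. Thus $M(y,z)$ satisfies hypothesis (1) of Proposition 5.2.

*Nondegeneracy of the flips.* Let $\mathcal C^1\subset\mathcal C^\circ$ be the common kernel of $u_1$ and $u_2$. The restriction of $\beta$ to $\mathcal C^1$ is fixed by the conditioning. Let $Z$ be its radical, $I$ a complement of $Z$, and $G$ the form on the dual of $I$ which is inverse to $\beta|_I$. If $s(a)\le k$ at some vertex, then $\dim Z\le k+2$. We assume this bound.

We claim that for $j\in\mathcal J$ and $l\in\mathcal J'$, the rank of $G$ on $V_j\times V_l$ tends to infinity. Consider the functionals in $V_j$ which are supported on a fixed set of $\lfloor\frac12\log L\rfloor$ primes and vanish on $Z$. They form a space of dimension at least $\frac12\log L-k-4$. Let $\eta$ be a nonzero member.

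There is a nonzero $c\in I$ with $\beta(\cdot,c)=\eta$ on $\mathcal C^1$. On $\mathcal C$ we then have $\beta(\cdot,c)\in\eta+\langle u_1,u_2\rangle$, so $c$ is nearly Selmer. It is not in $\mathcal T$, so it is balanced on the edge $4l$. Hence $G(\eta,\cdot)$ is nonzero on $V_l$, which proves the claim.

Before we condition on the uncontrolled bit, Proposition 4.4 shows that the position of a draw in its $V_j$-orbit is within $o(1)$ of uniform, on average. Fix $\kappa>0$. After conditioning on that bit, and outside probability $O(N\kappa)+o(1)$, each position has a law within $o(1)$ of one with density at most $1/\kappa$.

For functions $A,A'$ bounded by $1$, and uniform $x\in V_j$, $x'\in V_l$, Cauchy–Schwarz gives
$$\big|\mathbb E\,A(x)A'(x')(-1)^{G(x,x')}\big|\le2^{-\frac12\operatorname{rank}(G|_{V_j\times V_l})}=o(1).$$
A nontrivial character of the matrix $(G(\eta_j,\eta_l))_{j,l}$ involves some entry $(j,l)$. Fixing all draws except one for $j$ and one for $l$ puts its expectation in this form, up to a factor $\kappa^{-2}$ and an error $o(1)$. So the matrix is asymptotically uniform. Taking $\kappa=\varepsilon/N$, it has an $N_0\times N_0$ identity submatrix outside probability $O(\varepsilon)+o(1)$.

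*Conclusion.* Choose a basis of $\mathcal C^\circ$ consisting of two vectors dual to $u_1,u_2$, a basis of $Z$, and a basis of $I$. The change between the two coordinate systems in Proposition 2.7 depends only on the edge data. So constant row and column operations make $M(y,z)$ reduce to the Gram matrix of (7) in this basis. The event $\mathcal D$ then becomes degeneracy.

Fix the variables outside the identity submatrix in any way. All hypotheses of Proposition 5.2 hold, with $O$ indexing the first two vectors and the basis of $Z$. Hence $\mathcal D$ holds at a proportion at most $2^{1-K}<2\varepsilon$ of the vertices. Every vertex has the law of the model, so averaging over cubes proves (6). ∎

**Corollary 6.3** (Theorem 1.2). *For every $\varepsilon>0$ and all sufficiently large $g$, the tuples with $\operatorname{rank}J_a(\mathbb Q)\le1$ have lower density at least $1-\varepsilon$. Those with $J_a(\mathbb Q)=J_a[2]$ have lower density at least $\frac12-\varepsilon$.*

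*Proof.* By Theorem 6.2, it suffices to show that $J_a(\mathbb Q)_{\mathrm{tors}}=J_a[2]$ for almost all $a$. The geometric monodromy of the family contains the squares of the transvections along a basis of vanishing cycles. It therefore fixes no point of order $4$ or of odd prime order. By Hilbert's irreducibility theorem, each such order occurs rationally with density zero.

Outside a set of arbitrarily small density, $C_a$ has good reduction at some odd prime of bounded size. This bounds the order of the torsion subgroup, so only finitely many orders need to be excluded. ∎

## References

[AB] N. Alon and R. Beigel, *Lower bounds for approximations by low degree polynomials over $\mathbb Z_m$*, Proc. 16th IEEE Conference on Computational Complexity (2001).

[Al] D. Aldous, *Representations for partially exchangeable arrays of random variables*, J. Multivariate Anal. 11 (1981).

[BG] M. Bhargava and B. H. Gross, *The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point*, arXiv:1208.1007.

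[BS] M. Bhargava and A. Shankar, *The average size of the 5-Selmer group of elliptic curves is 6, and the average rank is less than 1*, arXiv:1312.7859.

[FI] J. Friedlander and H. Iwaniec, *Ternary quadratic forms with rational zeros*, J. Théor. Nombres Bordeaux 22 (2010), 97–113.

[HB] D. R. Heath-Brown, *The size of Selmer groups for the congruent number problem, II*, with an appendix by P. Monsky, Invent. Math. 118 (1994), 331–370.

[Ih] Y. Ihara, *Profinite braid groups, Galois representations and complex multiplications*, Ann. of Math. 123 (1986).

[Ka] I. Kátai, *A remark on a theorem of H. Daboussi*, Acta Math. Hungar. 47 (1986).

[KMT] H. Kodani, M. Morishita and Y. Terashima, *Arithmetic topology in Ihara theory*, Publ. Res. Inst. Math. Sci. 53 (2017).

[KS] P. Koymans and A. Smith, *Tamagawa ratios and unbounded Selmer moments*, arXiv:2606.31649.

[La] A. Lachand, *On the representation of friable integers by linear forms*, Acta Arith. 181 (2017).

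[Pat] R. Paterson, *Quadratic twists as random variables*, arXiv preprint (2024).

[PS1] B. Poonen and M. Stoll, *The Cassels–Tate pairing on polarized abelian varieties*, Ann. of Math. 150 (1999).

[PS2] B. Poonen and M. Stoll, *Most odd degree hyperelliptic curves have only one rational point*, Ann. of Math. 180 (2014).

[RT] P. Raghavendra and N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, Proc. SODA (2012).

[SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.

[SGA7] A. Grothendieck, P. Deligne and N. Katz, *Groupes de monodromie en géométrie algébrique*, Lecture Notes in Math. 288 and 340.

[Sm1] A. Smith, *The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II*, arXiv:2207.05674 and arXiv:2207.05143.

[Sm2] A. Smith, *The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture*, arXiv preprint (2025).

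[Yu] G. Yu, *Average size of 2-Selmer groups of elliptic curves, I*, Trans. Amer. Math. Soc. 358 (2006).
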